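\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem{corollary}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\F{\mathcal F}
\def\G{\mathcal G}
\def\dd{\mathsf d}

\title[The invariant measure at arbitrary disorder]{Asymptotic expansion and Gaussian fluctuations of the invariant measure for ballistic random walk at arbitrary disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the invariant measure of the environmental process of a ballistic random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$, $d\ge2$, with no restriction on the strength of the disorder. We expand its density on half-spaces to all orders, the small parameter being the inverse distance to the particle. We deduce that the invariant density has Gaussian scaling limits, that its correlations decay like $n^{-(d-1)/2}$ along the velocity, and that its sums over balls of radius $r$ fluctuate like $r^{(d+1)/2}$. The limits are explicit in terms of the velocity and two matrices. They vanish if and only if the local drift is almost surely parallel to the velocity.
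\end{abstract}

\maketitle

\section{Introduction}

For a random walk in a non-reversible random environment, little is known about the invariant measure of the environmental process beyond its existence. Campos and Ram\'\i rez \cite{CR17} computed its finite dimensional marginals to first order when the environment is a small perturbation of a homogeneous one. We prove that an expansion of the same shape holds for every ballistic walk, to all orders and on entire half-spaces. We then use it to determine the law of the invariant density at large scales.

Let $V:=\{e\in\Z^d:|e|_1=1\}$. An \emph{environment} $\omega$ assigns to each $x\in\Z^d$ a probability vector $\omega(x)=\{\omega(x,e):e\in V\}$. Under the law $\P$ these vectors are i.i.d., and $\omega(x,e)\ge\kappa$ for some $\kappa>0$. The \emph{quenched law} $P_{x,\omega}$ is that of the Markov chain $(X_n)$ which starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega(y,e)$. The \emph{annealed law} $P_x:=\P\otimes P_{x,\omega}$ is the joint law of the environment and the walk. We write $\theta_x\omega:=\omega(x+\cdot)$, call $(\theta_{X_n}\omega)_{n\ge0}$ the \emph{environmental process}, and call $\dd(\omega):=\sum_e\omega(0,e)e$ the \emph{local drift}.

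Throughout, $d\ge2$ and Sznitman's condition $(T)$ holds. This means that, for all $l$ in some open set of directions, the $P_0$-probability of leaving $\{|x\cdot l|\le L\}$ through its negative side decays exponentially in $L$. The local drift condition of \cite{CR17} implies $(T)$. By \cite{OAI26} and \cite[Section 8]{RRSW26}, $(T)$ is equivalent to directional transience and to ballisticity, so all ballistic walks are covered. We rely on two known consequences of $(T)$.

\begin{itemize}
\item[(A)] \cite{Sz01} The walk has a velocity $v\neq0$ and satisfies an annealed central limit theorem. Condition $(T)$ holds in every direction $l$ with $l\cdot v>0$.
\item[(B)] (\cite{BCR16} for $d\ge4$, \cite{Pe22} for $d=2,3$.) The environmental process has an invariant probability measure $\Q$ equivalent to $\P$, and $g:=d\Q/d\P$ has finite moments. We only use $\E[g^4]<\infty$.
\end{itemize}
By Kozlov's theorem \cite{Ko85}, $\Q$ is unique and ergodic. It is the limiting invariant measure of \cite{SZ99,CR17}.

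Choose the axes so that $v_1>0$. For $x=(x_1,\bar x)$ we call $x_1$ the \emph{level} of $x$, and we put
$$x^\perp:=\bar x-\frac{x_1}{v_1}\bar v\in\R^{d-1},$$
with coordinates indexed by $2,\dots,d$. Let $\Sigma$ be the limiting covariance of $X_n^\perp/\sqrt{v_1n}$ under $P_0$. It is positive definite. For $f:\Z^d\to\R$ and $2\le j\le d$ put $\nabla_jf(z):=f(z+e_j)-f(z)$. We write $\nabla:=(\nabla_2,\dots,\nabla_d)$, and $\nabla^\alpha$ for a multi-index $\alpha=(\alpha_2,\dots,\alpha_d)$. For functions of $(t,y)\in\R\times\R^{d-1}$, $\nabla$ is the gradient in $y$. Let $\hat P$ be $P_0$ conditioned on never visiting a negative level, and define
$$J(z):=\hat E\Big[\sum_{n\ge0}1_{\{X_n=-z\}}\Big].$$

Order $\Z^d$ lexicographically, comparing levels first. Let $\G_z$ and $\G_{z-}$ be generated by the $\omega(x)$ with $x\preceq z$ and $x\prec z$, respectively. A $\G_0$-measurable $\zeta\in L^2(\P)$ with $\E[\zeta|\G_{0-}]=0$ will be called an \emph{innovation}. Its translates $\zeta(\theta_z\omega)$ are martingale differences. Finally, let $\Q_n$ and $\P_n$ be the restrictions of $\Q$ and $\P$ to the half-space $H_n:=\{x:x_1\le-n\}$.

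\begin{theo}\label{t1}
There are innovations $\zeta_\alpha$, $|\alpha|\ge1$, with the following properties. Here $\zeta\in\R^{d-1}$ is the vector of those with $|\alpha|=1$, and $\Gamma:=\E[\zeta\zeta^{\mathsf T}]$.
\begin{itemize}
\item[(i)] For every $K\ge1$, with an error measured in $L^2(\P)$,
\begin{equation}\label{exp}
\frac{d\Q_n}{d\P_n}=1+\sum_{z\in H_n}\ \sum_{1\le|\alpha|\le K}\zeta_\alpha(\theta_z\omega)\,\nabla^\alpha J(z)+O\big(n^{-\frac{d-1}4-\frac K2}\big).
\end{equation}
\item[(ii)] Under $\P$, $n^{(d-1)/4}(d\Q_n/d\P_n-1)$ converges in law to $\mathcal N(0,\sigma^2)$, where
$$\sigma^2:=\frac{{\rm tr}(\Gamma\Sigma^{-1})}{(d-1)\,v_1^2\,(4\pi)^{(d-1)/2}\sqrt{\det\Sigma}}.$$
\item[(iii)] For $a\in\R^{d-1}$, we have $a\cdot\Gamma a=0$ if and only if $a\cdot\dd(\omega)^\perp=0$ almost surely.
\end{itemize}
\end{theo}

Taking conditional expectations in \eqref{exp} expands the restriction of $\Q$ to any subset of $H_n$, finite or not.

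The field $g(\theta_x\omega)$, $x\in\Z^d$, is the stationary density of a system of independent walkers in $\omega$. Our second theorem gives its scaling limits. Let $p_t$ be the centered Gaussian density on $\R^{d-1}$ with covariance $t\Sigma$, let $\hat\varphi(k):=\int\varphi(y)e^{-ik\cdot y}dy$, and put
$$s(k):=\frac{1}{(2\pi)^{d-1}v_1^2}\,\frac{k\cdot\Gamma k}{k\cdot\Sigma k}.$$

\begin{theo}\label{t2}
Let $\varphi\in C_c^\infty(\R\times\R^{d-1})$. The following limits hold in law under $\P$, and the variances converge too.
\begin{itemize}
\item[(i)] With $u_\varphi(t,\cdot):=v_1^{-1}\int_t^\infty p_{t'-t}*\varphi(t',\cdot)\,dt'$, as $L\to\infty$,
$$L^{-\frac{d+3}4}\sum_x\varphi\Big(\frac{x_1}L,\frac{x^\perp}{\sqrt L}\Big)\big(g(\theta_x\omega)-1\big)\ \Longrightarrow\ \mathcal N\Big(0,\int_{\R^d}\nabla u_\varphi\cdot\Gamma\nabla u_\varphi\Big).$$
\item[(ii)] With $\varphi_0:=\int\varphi(t,\cdot)\,dt$, as $r\to\infty$,
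$$r^{-\frac{d+1}2}\sum_x\varphi\Big(\frac{x_1}r,\frac{x^\perp}r\Big)\big(g(\theta_x\omega)-1\big)\ \Longrightarrow\ \mathcal N\Big(0,\int s(k)|\hat\varphi_0(k)|^2dk\Big).$$
\end{itemize}
\end{theo}

By linearity the convergence is joint in $\varphi$. The limit in (i) is the stationary solution of
$$\partial_tU=\tfrac12{\rm div}(\Sigma\nabla U)-v_1^{-1}{\rm div}(\Gamma^{1/2}\Xi),$$
where $\Xi$ is an $\R^{d-1}$-valued white noise. The limit in (ii) is constant along the velocity. The size $r^{(d+1)/2}$ should be compared with the size $r^{d/2}$ of a sum of independent variables.

\begin{corollary}\label{c1}
{\rm(i)} As $x_1=n\to\infty$, uniformly in $\bar x$,
$${\rm Cov}_\P(g,g\circ\theta_x)=n^{-\frac{d-1}2}\Big(\int s(k)\,e^{-k\cdot\Sigma k/2}\cos\Big(\frac{k\cdot x^\perp}{\sqrt n}\Big)dk+o(1)\Big).$$
{\rm(ii)} We have $\|\Q_n-\P_n\|_{TV}=(\sigma/\sqrt{2\pi}+o(1))\,n^{-(d-1)/4}$. The same expression is a lower bound for the total variation distance between $\Q$ and the law of $\theta_{X_n}\omega$ under $P_0$.
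\end{corollary}

Absolute continuity of $\Q$ was proved by Bolthausen and Sznitman \cite{BS02} at low disorder in $d\ge4$, and by Rassoul-Agha \cite{RA03} on half-spaces, before the general results quoted in (B). Berger, Cohen and Rosenthal \cite{BCR16} also showed that $g$ is the prefactor in the quenched local limit theorem. The expansions of Sabot \cite{Sa04} for the velocity and of \cite{CR17} for $\Q$ are perturbative. Gaussian fluctuations governed by an additive stochastic heat equation are known when the environment is refreshed at every step \cite{BRS06}. There is also a complete fluctuation theory for reversible environments; see \cite{DGO20} and its references. To our knowledge, no scaling limit or correlation asymptotics for $g$ was known for a static ballistic environment.

Our results have two limitations. We say nothing about walks with zero velocity, for which the existence of $g$ at arbitrary disorder remains the main open problem. Also, $\Gamma$ is given by the series \eqref{zeta} and not in closed form.

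The proof combines several earlier ideas. Geometric Ces\`aro averages and one-site perturbations of the Green function come from \cite{Sa04,CR17}. Measuring the influence of a site by resampling it is standard in quantitative homogenization \cite{GO11}, where the homogenization commutator of \cite{DGO20} plays a role similar to that of $\zeta$. Revealing the environment in the direction of the motion is used in \cite{BS02,BZ08}. The new step is Proposition \ref{main}. When sites are revealed in this order, each martingale increment of a linear statistic of $g$ is \emph{exactly} a rapidly decreasing random kernel applied to a deterministic potential. No estimate on the gradient of the quenched Green function is needed, and this is why no smallness is required.

Section \ref{plane} specializes the results to $d=2$, and Section \ref{formal} explains \eqref{exp} informally. Section \ref{res} studies the effect of resampling one site, and Section \ref{green} the annealed Green function. The martingale increments are expanded in Section \ref{incr}. Parts (i) and (ii) of Theorem \ref{t1} are proved in Section \ref{pf1}, Theorem \ref{t2} and Corollary \ref{c1} in Section \ref{pf2}, and part (iii) of Theorem \ref{t1} in Section \ref{ker}.

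\section{Ballistic walks in $d=2$}\label{plane}

In the plane $\Sigma$ and $\Gamma$ are numbers. Put $\varrho:=\Gamma/(v_1^2\Sigma)$, so that $s(k)=\varrho/2\pi$. Evaluating the integrals above gives the following.

\begin{corollary}
Let $d=2$. Then $\varrho>0$ unless the local drift is almost surely parallel to $v$. As $x_1=n\to\infty$,
$${\rm Cov}_\P(g,g\circ\theta_x)=\frac{\varrho}{\sqrt{2\pi\Sigma n}}\exp\Big(-\frac{(x^\perp)^2}{2\Sigma n}\Big)+o(n^{-1/2}).$$
Moreover $\sigma^2=\varrho/\sqrt{4\pi\Sigma}$, and the limiting variance in Theorem \ref{t2}{\rm(ii)} is $\varrho\int\varphi_0^2$.
\end{corollary}

At large Euclidean scales, $g-1$ is therefore a white noise of intensity $\varrho$ across the flow, and is constant along the flow.

\section{Informal derivation of the expansion}\label{formal}

This section is not used in the proofs. Change $\omega(z)$ at a site $z$ far behind the particle. This displaces the mass that flows through $z$, and so creates a dipole. On average, the dipole acts on the density at the origin through a gradient of the annealed Green function $J$. Since $J$ solves a heat equation at large scales, its derivative along $v$ is of second order, and only $\nabla J$ remains. This gives the term $\zeta(\theta_z\omega)\cdot\nabla J(z)$, where $\zeta$ is the dipole moment. Higher multipoles give the other terms.

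Suppose that $\omega(z,e)=p(e)+\epsilon\bar\xi(z,e)$ with $\bar\xi$ centered and $\epsilon$ small. Then the flow through $z$ is close to $1$ and $\zeta\approx\epsilon\sum_e\bar\xi(0,e)e^\perp$. Hence $\zeta(\theta_z\omega)\cdot\nabla J(z)\approx\epsilon\sum_e\bar\xi(z,e)J(z+e)$, which is the first order term of \cite{CR17}.

\section{Resampling the environment at one site}\label{res}

Constants $C,c$ may depend on the law of the environment, and $M$ denotes an arbitrarily large exponent. A function $B$ on $\Z^d$ with values in a normed space is \emph{rapidly decreasing} if $\sum_x(1+|x|)^M\|B(x)\|<\infty$ for all $M$. Let $\F_m$ be generated by the $\omega(x)$ with $x_1\le m$.

A time $k\ge1$ is a \emph{regeneration time} if $X_i\cdot e_1<X_k\cdot e_1\le X_j\cdot e_1$ for all $i<k\le j$. These times $\tau_1<\tau_2<\cdots$ cut the path into \emph{blocks}. The \emph{height} of a block is the number of levels it gains. We use the following facts from \cite{SZ99,Sz01}.
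\begin{itemize}
\item[(R1)] Under $P_x$, given the path up to $\tau_i$ and the environment strictly below the level of $X_{\tau_i}$, the path $X_{\tau_i+\cdot}-X_{\tau_i}$ has law $\hat P$. Under $\hat P$ the blocks are i.i.d.
\item[(R2)] $\tau_1$ has finite moments of all orders under $P_0$ and under $\hat P$.
\item[(R3)] $v=\hat EX_{\tau_1}/\hat E\tau_1$. In particular $\hat EX_{\tau_1}^\perp=0$, and $\Sigma=\hat E[X^\perp_{\tau_1}(X^\perp_{\tau_1})^{\mathsf T}]/\hat E[X_{\tau_1}\cdot e_1]$.
\end{itemize}

Let $N_m$ be the number of visits to level $m$. They all occur in a single block, whose duration we call $S_m$. Summing over the level at which this block starts gives
$$P_0(S_m>t)\le P_0(\tau_1>t)+\sum_{j\ge0}\hat P(\tau_1>t\vee j).$$
So $N_m\le S_m$ have moments of all orders, uniformly in $m$, under $P_0$ and $\hat P$.

Let $G(x,y)$ be the quenched Green function. We have $G(0,y)\le E_{0,\omega}N_{y_1}$. If $y_1<0$, we also have $G(0,y)\le E_{0,\omega}[\tau_1;\tau_1\ge|y|_1]$. By Jensen's inequality, for every $p<\infty$,
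\begin{equation}\label{Gb}
\sup_y\|G(0,y)\|_p<\infty,\qquad \|G(0,y)\|_p\le C_{p,M}|y|^{-M}\quad\text{if }y_1<0.
\end{equation}

Put $\pi(x):=g(\theta_x\omega)$. The invariance of $\Q$ says that $\pi$ is an invariant measure for the quenched walk. Let $\omega^z$ be $\omega$ with $\omega(z)$ replaced by an independent copy. We write $\pi^z$ and $G^z$ for the corresponding quantities, and $\E$ also averages over the copy.

\begin{lemma}\label{resample}
\begin{itemize}
\item[(i)] Almost surely, for all $x$ and $z$,
$$\pi(x)-\pi^z(x)=\pi^z(z)\sum_{e\in V}\big(\omega(z,e)-\omega^z(z,e)\big)G(z+e,x).$$
\item[(ii)] $\pi^z(z)\le\pi(z)G^z(z,z)$.
\item[(iii)] $\|g-\E[g|\F_R]\|_3\le C_MR^{-M}$ for $R\ge1$.
\item[(iv)] There is an $\F_{-1}$-measurable $h$ with $0<h\le g$ almost surely.
\end{itemize}
\end{lemma}

\begin{proof}
For $0<\delta<1$ put
$$G_\delta(x,y):=\sum_n\delta^nP_{x,\omega}(X_n=y),\qquad g_\delta:=(1-\delta)\sum_yG_\delta(y,0).$$
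Thus $g_\delta$ is the density of the law of the environmental process at a geometric time. If $\mathcal R^*$ is the adjoint in $L^2(\Q)$ of the kernel of that process, then $g_\delta/g=(1-\delta)\sum_n\delta^n(\mathcal R^*)^n(1/g)$. Since $1/g\in L^1(\Q)$ has mean $1$ and $\Q$ is ergodic, the mean ergodic theorem gives $g_\delta\to g$ in $L^1(\P)$ as $\delta\to1$.

(i) Summing the resolvent identity over the starting point, we obtain
$$g_\delta(\theta_x\omega)-g_\delta(\theta_x\omega^z)=\delta\, g_\delta(\theta_z\omega^z)\sum_e\big(\omega(z,e)-\omega^z(z,e)\big)G_\delta(z+e,x).$$
Both $\omega$ and $\omega^z$ have law $\P$, and $G_\delta\uparrow G<\infty$. So we may let $\delta\to1$.

(ii) Exchange $\omega$ and $\omega^z$ in (i), take $x=z$, and use $\sum_e\omega^z(z,e)G^z(z+e,z)=G^z(z,z)-1$.

(iii) Reveal the sites above level $R$ one at a time. Each martingale increment of $g$ is a conditional expectation of some $\pi(0)-\pi^z(0)$. Hence
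$$\|g-\E[g|\F_R]\|_3\le\sum_{z_1>R}\|\pi(0)-\pi^z(0)\|_3\le\|g\|_4\sum_{z_1>R}\sum_e\|G(z+e,0)\|_{12},$$
and \eqref{Gb} applies.

(iv) Let $T_n$ be the hitting time of level $n$, and put
$$h_\delta:=(1-\delta)\sum_{x_1<0}E_{x,\omega}[\delta^{T_0};X_{T_0}=0].$$
This variable is $\F_{-1}$-measurable and at most $g_\delta$. Since $E_0T_n\le E_0\tau_n\le Cn$, Jensen's inequality gives $\E h_\delta=(1-\delta)\sum_{n\ge1}E_0\delta^{T_n}\ge c$ for $\delta\ge1/2$. The $h_\delta$ are uniformly integrable along any sequence $\delta\to1$. So they have a weak limit point $h_0$, which is $\F_{-1}$-measurable, with $0\le h_0\le g$ and $\E h_0>0$. Put $h:=\sup_{y_1=0}\kappa^{|y|_1}h_0(\theta_y\omega)$. Invariance gives $\pi(0)\ge\kappa^{|y|_1}\pi(y)$, so $h\le g$. The translations within a level are ergodic, so $h>0$ almost surely.
\end{proof}

\section{Annealed Green function estimates}\label{green}

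For a finitely supported $\psi:\Z^d\to\R$ define the potential
$$U\psi(z):=\hat E\sum_{n\ge0}\psi(z+X_n)=\sum_xJ(z-x)\psi(x).$$
It is bounded, and $U$ commutes with each $\nabla_j$. For a rapidly decreasing kernel $B$ write $Bf(z):=\sum_xB(x)f(z+x)$ and $\langle B\rangle:=\sum_xB(x)$. Finally, put
$$\Lambda_K:=|\psi|+\sum_{|\alpha|=K+1}|\nabla^\alpha U\psi|.$$
The next lemma is a Taylor formula for $U\psi$ in which differences across levels do not appear.

\begin{lemma}\label{taylor}
Let $B$ be a rapidly decreasing kernel with values in a Banach space. There are elements $c_\alpha$, $|\alpha|\ge1$, of that space, and for each $K\ge0$ a rapidly decreasing $q:\Z^d\to[0,\infty)$, such that for all $\psi$ and $z$,
$$\Big\|BU\psi(z)-\langle B\rangle U\psi(z)-\sum_{1\le|\alpha|\le K}c_\alpha\nabla^\alpha U\psi(z)\Big\|\le q\Lambda_K(z).$$
The vector of the $c_\alpha$ with $|\alpha|=1$ is $\sum_xx^\perp B(x)$.
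\end{lemma}

\begin{proof}
It suffices to find rapidly decreasing kernels $B_2,\dots,B_d,B_*$, not depending on $\psi$, such that
\begin{equation}\label{step}
BU\psi=\langle B\rangle U\psi+\sum_{j=2}^dB_j\nabla_jU\psi+B_*\psi,\qquad\langle B_j\rangle=\sum_xx^\perp_jB(x).
\end{equation}
Indeed, we can then apply \eqref{step} again to each pair $(B_j,\nabla_j\psi)$, and iterate.

Consider first the scalar kernel $B=1_{\{e_i\}}$. For $i\ge2$, \eqref{step} is the definition of $\nabla_i$. For $i=1$, let $X$ and $X'-e_1$ be independent with law $\hat P$. The levels of their regeneration points, starting points included, are independent renewal processes started at $0$ and at $1$. The increments have all moments and equal $1$ with positive probability. So the first common renewal has all moments \cite[Chapter II]{Li92}. Let $t$ and $t'$ be the corresponding regeneration times, which have all moments by (R2). Conditionally on either walk, the number of blocks used by the other one is a stopping time. Therefore
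\begin{align*}
U\psi(z+e_1)-U\psi(z)={}&E\big[U\psi(z+X'_{t'})-U\psi(z+X_t)\big]\\
&+E\Big[\sum_{n<t'}\psi(z+X'_n)-\sum_{n<t}\psi(z+X_n)\Big].
\end{align*}
The second line has the form $B_*\psi(z)$. The points $X_t$ and $X'_{t'}$ lie on the same level. Telescoping along a shortest path between them puts the first expectation in the form $\sum_jB_j\nabla_jU\psi(z)$. All these kernels are rapidly decreasing, because $t$ and $t'$ have all moments. By Wald's identity and (R3), the vector of the $\langle B_j\rangle$ is $E[(X'_{t'}-X_t)^\perp]=e_1^\perp$.

For $B=1_{\{x\}}$, telescope along a shortest path from $0$ to $x$. This gives \eqref{step} with kernels whose weighted norms $\sum_y(1+|y|)^M|\cdot(y)|$ are at most $C_M(1+|x|)^{M+1}$. Multiplying by $B(x)$ and summing over $x$ gives the general case.
\end{proof}

Let $\T:=[-\pi,\pi]^{d-1}$. For $m\ge0$ and $k\in\T$ put
$$\gamma_m(k):=\sum_{z_1=-m}J(z)e^{-ik\cdot z^\perp}=\hat E\sum_n1_{\{X_n\cdot e_1=m\}}e^{ik\cdot X_n^\perp}.$$

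\begin{lemma}\label{fourier}
{\rm(i)} $|\gamma_m(k)|\le Ce^{-cm|k|^2}+C_M(1+m)^{-M}$.

{\rm(ii)} If $m\to\infty$ and $\sqrt m\,k_m\to k$, then $\gamma_m(k_m)\to v_1^{-1}e^{-k\cdot\Sigma k/2}$.

{\rm(iii)} For every $\alpha$ and $\epsilon>0$, the restriction of $\nabla^\alpha J$ to level $-m$ has $\ell^2$, $\ell^\infty$ and $\ell^1$ norms at most, respectively,
$$C(1+m)^{-\frac{d-1}4-\frac{|\alpha|}2},\qquad C(1+m)^{-\frac{d-1}2-\frac{|\alpha|}2},\qquad C(1+m)^{\epsilon-\frac{|\alpha|}2}.$$
\end{lemma}

\begin{proof}
(i) Condition on the heights of all the blocks. The blocks remain independent, and the index of the block that visits level $m$ is determined. By ellipticity, a block of height one has each of the displacements $e_1,e_1+e_2,\dots,e_1+e_d$ with positive probability. So its characteristic function at $k$ has modulus at most $e^{-c|k|^2}$. If $b_m$ is the number of blocks of height one before the block that visits level $m$, it follows that
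$$|\gamma_m(k)|\le\hat E[N_me^{-cb_m|k|^2}].$$
By (R2), for small $c'>0$ we have $\hat P(b_m<c'm)\le C_Mm^{-M}$. The Cauchy--Schwarz inequality concludes.

(ii) Let $t$ be the first regeneration time at a level at least $m-m^{1/4}$. With probability tending to one, $X_t\cdot e_1\le m-m^{1/4}/2$, and all the visits to level $m$ occur within $m^{1/3}$ steps after $t$. As $N_m$ is bounded in $L^2$, (R1) gives
$$\gamma_m(k_m)=\hat E\big[e^{ik_m\cdot X_t^\perp}\,\nu(m-X_t\cdot e_1)\big]+o(1),\qquad \nu(j):=\hat EN_j.$$
By the renewal theorem and (R3), $\nu(j)\to1/v_1$ as $j\to\infty$. By the central limit theorem for randomly indexed sums, $X_t^\perp/\sqrt m$ converges in law to $\mathcal N(0,\Sigma)$.

(iii) On the Fourier side, $\nabla_j$ is multiplication by $e^{ik_j}-1$. The first two bounds thus follow from (i), by Plancherel's identity and Fourier inversion. At every visit to level $m$, $|X^\perp|$ is at most $\max_{i\le m}|X^\perp_{\tau_i}|+CS_m$, which is $O(\sqrt m)$ in every $L^p$. So $J$ has mass $O(m^{-M})$ on the part of level $-m$ where $|z^\perp|>m^{1/2+\epsilon}$. On the remaining part, use the $\ell^2$ bound and the Cauchy--Schwarz inequality.
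\end{proof}

\section{Expansion of the martingale increments}\label{incr}

For a finitely supported $\psi$ put
$$Y:=\sum_x\psi(x)\pi(x),\qquad\Delta_z:=\E[Y|\G_z]-\E[Y|\G_{z-}].$$
Recall the Hoeffding decomposition of $Y$ into orthogonal components indexed by the finite subsets of $\Z^d$. The variable $\Delta_z$ collects the components whose index has maximal element $z$. Hence the $\Delta_z$ are orthogonal, and for every $A\subset\Z^d$,
\begin{equation}\label{hoef}
\E[Y|\omega_A]-\E Y=\sum_{z\in A}\E[\Delta_z|\omega_A],
\end{equation}
where $\omega_A$ is the environment in $A$.

\begin{proposition}\label{main}
There are innovations $\zeta_\alpha$, $|\alpha|\ge1$, and for each $K\ge1$ a rapidly decreasing $q\ge0$, such that for all $\psi$ and $z$,
$$\Big\|\Delta_z-\sum_{1\le|\alpha|\le K}\zeta_\alpha(\theta_z\omega)\nabla^\alpha U\psi(z)\Big\|_2\le q\Lambda_K(z).$$
\end{proposition}

\begin{proof}
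By translation invariance we may take $z=0$. Put $\eta(e):=\omega(0,e)-\omega^0(0,e)$ and $u(x):=\sum_yG(x,y)\psi(y)$. By Lemma \ref{resample}(i),
\begin{equation}\label{W}
W:=Y(\omega)-Y(\omega^0)=\pi^0(0)\sum_e\eta(e)u(e),\qquad\Delta_0=\E[W|\G_0].
\end{equation}
The two factors of $W$ are correlated through the environment ahead of the origin. We separate them level by level.

Let $\F'_R$ be generated by $\F_R$ and the copy $\omega^0(0)$. Put $\pi_1:=\E[\pi^0(0)|\F'_1]$, and for $R\ge2$ put $\pi_R:=\E[\pi^0(0)|\F'_R]-\E[\pi^0(0)|\F'_{R-1}]$. By Lemma \ref{resample}(iii), $\pi^0(0)=\sum_R\pi_R$ and $\|\pi_R\|_3\le C_MR^{-M}$. The variable $\pi_R\eta(e)$ is $\F'_R$-measurable, $u(e)$ is in $L^6$ and is independent of the copy, and $\G_0\subset\F_R$. Therefore
\begin{equation}\label{sumR}
\Delta_0=\sum_{R\ge1}\E\Big[\pi_R\sum_e\eta(e)\,\E[u(e)|\F_R]\,\Big|\,\G_0\Big].
\end{equation}

Let $\sigma_R$ be the first regeneration time at a level strictly above $R$. For $|x|_1\le1$, (R1) gives
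\begin{equation}\label{reg}
\E[u(x)|\F_R]=\sum_yP_x(X_{\sigma_R}=y|\F_R)\,U\psi(y)+\sum_yE_x\Big[\sum_{n<\sigma_R}1_{\{X_n=y\}}\Big|\F_R\Big]\psi(y).
\end{equation}
Both coefficients at $y$ are at most $E_x[\sigma_R1_{\{\sigma_R+1\ge|y|_1\}}|\F_R]$. Since $\sigma_R\le\tau_{R+2}$, their $L^6$ norms are at most $C_MR^{M+1}(1+|y|)^{-M}$.

Insert \eqref{reg} in \eqref{sumR}. By H\"older's inequality, and because $\|\pi_R\|_3$ decays faster than any power, we obtain
$$\Delta_0=BU\psi(0)+B'\psi(0).$$
Here $B$ and $B'$ are rapidly decreasing kernels with values in $L^2(\G_0)$ that do not depend on $\psi$, and
$$B(y)=\sum_{R\ge1}\E\Big[\pi_R\sum_e\eta(e)P_e(X_{\sigma_R}=y|\F_R)\,\Big|\,\G_0\Big].$$
We have $\langle B\rangle=0$, because $\sum_e\eta(e)=0$. Since $\E[\Delta_0|\G_{0-}]=0$, we may subtract from $B$ and $B'$ their conditional expectations given $\G_{0-}$. They then take values in the Banach space of innovations, and Lemma \ref{taylor} concludes.
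\end{proof}

The proof gives a formula for $\zeta$. With $\chi_R(x):=E_x[X^\perp_{\sigma_R}|\F_R]$,
\begin{equation}\label{zeta}
\zeta=\zeta^\circ-\E[\zeta^\circ|\G_{0-}],\qquad\zeta^\circ:=\sum_{R\ge1}\E\Big[\pi_R\sum_e\eta(e)\chi_R(e)\,\Big|\,\G_0\Big].
\end{equation}

\section{Proof of Theorem \ref{t1}, parts (i) and (ii)}\label{pf1}

Take $\psi=1_{\{0\}}$, so that $Y=g$ and $U\psi=J$. By \eqref{hoef},
$$\frac{d\Q_n}{d\P_n}=\E[g|\F_{-n}]=1+\sum_{z\in H_n}\Delta_z.$$
The errors in Proposition \ref{main} are martingale differences, hence orthogonal. So the squared $L^2$ norm of the error in \eqref{exp} is at most
$$\sum_{z\in H_n}(q\Lambda_K(z))^2\le C\sum_{z_1\le-n/2}\Lambda_K(z)^2+C_Mn^{-M}\sum_z\Lambda_K(z)^2.$$
By Lemma \ref{fourier}(iii), this is at most $C\sum_{m\ge n/2}m^{-(d-1)/2-K-1}\le Cn^{-(d-1)/2-K}$. This proves (i).

For (ii) we need a central limit theorem. Put $\Pi_Lx:=(x_1/L,x^\perp/\sqrt L)$. For $a\in\ell^2(\Z^d;\R^{d-1})$ define
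$$\mathsf F_La(t,k):=L^{\frac{3-d}4}\sum_{x_1=\lfloor Lt\rfloor}a(x)e^{-ik\cdot x^\perp/\sqrt L}\;1_{\{k\in\sqrt L\T\}}.$$
By Plancherel's identity, $\|a\|^2_{\ell^2}=(2\pi)^{1-d}\|\mathsf F_La\|^2_{L^2(\R^d)}$. For $A\in L^2(\R\times\R^{d-1};\R^{d-1})$, let $\hat A$ be its Fourier transform in the second variable.

\begin{lemma}\label{clt}
If $\mathsf F_La_L\to\hat A$ in $L^2(\R^d)$, then $\sum_z\zeta(\theta_z\omega)\cdot a_L(z)$ converges in law to $\mathcal N(0,\int A\cdot\Gamma A)$, and its variance converges. If moreover $A\in C_c^\infty$, then $\|a_L-L^{-(d+1)/4}A\circ\Pi_L\|_{\ell^2}\to0$.
\end{lemma}

\begin{proof}
Let $A\in C^\infty_c$ and $a'_L:=L^{-(d+1)/4}A\circ\Pi_L$. Then $\mathsf F_La'_L$ is a Riemann sum for $\hat A$. It has bounded support in $t$, and it is at most $C_M(1+|k|)^{-M}$ by summation by parts. So $\mathsf F_La_L'\to\hat A$ in $L^2$, which proves the last claim.

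The variables $Z_z:=\zeta(\theta_z\omega)\cdot a'_L(z)$, in lexicographic order, form a finite martingale difference array. The preimages under $\Pi_L$ of a fixed box form a F\o lner sequence. Hence the mean ergodic theorem gives $\sum_zZ_z^2\to\int A\cdot\Gamma A$ in $L^1$. Since $|\zeta|^2$ is integrable, $\E\max_zZ_z^2\to0$. McLeish's theorem \cite{Mc74} gives the convergence in law for $a_L'$.

The general case follows by approximating $A$ in $L^2$, because $\|\sum_z\zeta(\theta_z\omega)\cdot a(z)\|_2\le C\|a\|_{\ell^2}$.
\end{proof}

Apply the lemma with $L=n$ and $a_n:=n^{(d-1)/4}1_{H_n}\nabla J$. For $t<-1$ and $k\in\sqrt n\,\T$, the $j$-th coordinate of $\mathsf F_na_n(t,k)$ is
$$\sqrt n\,\big(e^{ik_j/\sqrt n}-1\big)\,\gamma_{-\lfloor nt\rfloor}(k/\sqrt n).$$
By Lemma \ref{fourier}(ii), $\mathsf F_na_n$ converges pointwise to $ik\,v_1^{-1}e^{-|t|k\cdot\Sigma k/2}1_{\{t<-1\}}$. By Lemma \ref{fourier}(i), it is bounded on $\{t<-1\}$ by $C|k|e^{-c|t||k|^2}$ plus a term that tends to $0$ in $L^2$. This bound is square integrable, so the convergence holds in $L^2$. The limiting variance is
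$$\frac{1}{(2\pi)^{d-1}v_1^2}\int_1^\infty\!\!\int k\cdot\Gamma k\;e^{-tk\cdot\Sigma k}\,dk\,dt=\frac1{v_1^2}\int_1^\infty p_{2t}(0)\frac{{\rm tr}(\Gamma\Sigma^{-1})}{2t}\,dt=\sigma^2.$$
Together with part (i) for $K=1$, this proves (ii).

\section{Proofs of Theorem \ref{t2} and Corollary \ref{c1}}\label{pf2}

\begin{proof}[Proof of Theorem \ref{t2}]
For $b\in\{1,1/2\}$ put
$$\psi_L(x):=L^{-b-\frac{d-1}4}\varphi\big(x_1/L^b,x^\perp/\sqrt L\big).$$
The case $b=1$ corresponds to (i), and the case $b=1/2$, $L=r^2$ to (ii). In both, the quantity of interest is $Y-\E Y$. By Proposition \ref{main} and orthogonality,
\begin{equation}\label{lin}
\Big\|Y-\E Y-\sum_z\zeta(\theta_z\omega)\cdot\nabla U\psi_L(z)\Big\|_2\le C\|\Lambda_1\|_{\ell^2}.
\end{equation}
For $l\in\Z$ let
$$\Phi_L(l,k):=L^{-\frac{d-1}2}\sum_{x_1=l}\varphi\big(l/L^b,x^\perp/\sqrt L\big)e^{-ik\cdot x^\perp/\sqrt L}.$$
This is a Riemann sum for $\hat\varphi(l/L^b,k)$. It vanishes unless $|l|\le CL^b$, and it is at most $C_M(1+|k|)^{-M}$ on $\sqrt L\,\T$. With $m:=\lfloor Lt\rfloor$, the $j$-th coordinate of $\mathsf F_L\nabla U\psi_L(t,k)$ equals
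$$\sqrt L\,\big(e^{ik_j/\sqrt L}-1\big)\,L^{-b}\sum_{l\ge m}\gamma_{l-m}(k/\sqrt L)\,\Phi_L(l,k).$$
By Lemma \ref{fourier}(i), this vanishes for $t>C$, and up to a term that tends to $0$ in $L^2$ it is bounded by $C|k|(1+|k|)^{-M}e^{-c(|t|-C)_+|k|^2}$. This function is square integrable because $d\ge2$. By Lemma \ref{fourier}(ii) and dominated convergence, $\mathsf F_L\nabla U\psi_L$ converges in $L^2$ to
\begin{align*}
&\frac{ik}{v_1}\int_t^\infty e^{-(t'-t)k\cdot\Sigma k/2}\hat\varphi(t',k)\,dt'=\widehat{\nabla u_\varphi}(t,k)&&\text{if }b=1,\\
&\frac{ik}{v_1}\,e^{-|t|k\cdot\Sigma k/2}\,\hat\varphi_0(k)\,1_{\{t<0\}}&&\text{if }b=1/2.
\end{align*}
One more difference produces an extra factor of at most $|k|/\sqrt L$, and $\|\psi_L\|^2_{\ell^2}\le CL^{-b}$. So $\|\Lambda_1\|_{\ell^2}\to0$, and the theorem follows from \eqref{lin} and Lemma \ref{clt}. For $b=1/2$, integrating in $t$ gives the variance $\int s(k)|\hat\varphi_0(k)|^2dk$.
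\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
(i) Apply Proposition \ref{main} with $K=1$ to $\psi=1_{\{0\}}$ and to $\psi=1_{\{x\}}$. Let $\rho:=q\Lambda_1$ be the error bound for the first choice. By orthogonality, ${\rm Cov}(g,g\circ\theta_x)$ differs from $\sum_z\nabla J(z)\cdot\Gamma\nabla J(z-x)$ by at most
$$C\sum_z\Big[\rho(z)\big(|\nabla J(z-x)|+\rho(z-x)\big)+|\nabla J(z)|\,\rho(z-x)\Big].$$
On each level, bound the first factor in $\ell^1$ and the second in $\ell^\infty$, using Lemma \ref{fourier}(iii). The levels $-m\le0$ contribute at most
$$C\sum_{m\ge0}\Big[(1+m)^{\epsilon-1}(n+m)^{-\frac d2}+(1+m)^{\epsilon-\frac12}(n+m)^{-\frac{d+1}2}\Big]\le Cn^{\epsilon-\frac d2}.$$
On a level $l>0$, $J$ vanishes and $\rho$ has mass $O(l^{-M})$. So the positive levels contribute $O(n^{-d/2})$. Both contributions are $o(n^{-(d-1)/2})$.

By Plancherel's identity, the main term is
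$$(2\pi)^{1-d}\sum_{m\ge0}\int_\T\sum_{i,j}\Gamma_{ij}(e^{\mathrm ik_i}-1)(e^{-\mathrm ik_j}-1)\,\gamma_m(k)\overline{\gamma_{m+n}(k)}\,e^{\mathrm ik\cdot x^\perp}dk.$$
Replace $k$ by $k/\sqrt n$ and $m$ by $\lfloor nt\rfloor$. By Lemma \ref{fourier} and dominated convergence, uniformly in $\bar x$, this equals
$$n^{-\frac{d-1}2}\Big(\frac1{(2\pi)^{d-1}v_1^2}\int_0^\infty\!\!\int k\cdot\Gamma k\;e^{-(t+\frac12)k\cdot\Sigma k}\,e^{\mathrm ik\cdot x^\perp/\sqrt n}\,dk\,dt+o(1)\Big).$$
Integrating in $t$ gives the claim.

(ii) We have $\|\Q_n-\P_n\|_{TV}=\frac12\E|d\Q_n/d\P_n-1|$. The variables in Theorem \ref{t1}(ii) are bounded in $L^2$, so their absolute moments converge. This gives the first claim. A path of $n$ steps does not use the environment more than $n$ levels below its endpoint. So the law of $\theta_{X_n}\omega$ coincides with $\P$ on $H_{n+1}$, which gives the second claim.
\end{proof}

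\section{The kernel of $\Gamma$}\label{ker}

It remains to prove Theorem \ref{t1}(iii).

Suppose first that $a\cdot\dd^\perp=0$ almost surely. Then $a\cdot X_n^\perp$ is a quenched martingale. Put $\beta(n):=\hat E[a\cdot X_n^\perp]$ for $n\ge0$ and $\beta(n):=0$ for $n<0$. This sequence is bounded, by Wald's identity, (R2) and (R3). By (R1), for $|x|_1\le1$,
$$a\cdot x^\perp=E_x\big[a\cdot X^\perp_{n\wedge\sigma_R}+\beta(n-\sigma_R)\,\big|\,\F_R\big].$$
Average over $n\le N$, and let $N\to\infty$ along a subsequence for which the averages of $\beta$ converge. We find that $a\cdot\chi_R(x)-a\cdot x^\perp$ is a constant independent of $x$. Hence
$$\sum_e\eta(e)\,a\cdot\chi_R(e)=a\cdot\big(\dd(\omega)-\dd(\omega^0)\big)^\perp=0,$$
and $a\cdot\zeta=0$ by \eqref{zeta}.

Suppose now that $a\cdot\zeta=0$ almost surely. We proceed in three steps.

\medskip\noindent
\emph{Step 1: test functions with an almost linear potential.} We construct a sequence $\psi_L$, with quenched potentials $u_L(x):=\sum_yG(x,y)\psi_L(y)$, such that
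\begin{gather}
\sup\Lambda_1\to0,\qquad\nabla U\psi_L(z)\to a\ \text{ for every }z,\label{seq1}\\
\sup_L\ \E\Big[\pi(0)\sum_e(u_L(e)-u_L(0))^2\Big]<\infty.\label{seq2}
\end{gather}
Choose $f\in C_c^\infty(\R^d)$ with $f(t,y)=a\cdot y$ near $[0,1]^d$. Put $\varphi:=-v_1(\partial_tf+\frac12{\rm div}(\Sigma\nabla f))$, so that $u_\varphi=f$. Start with $\psi_L:=L^{-1/2}\varphi\circ\Pi_L$. This function is supported on $O(L)$ levels, and $\hat EN_m\le C$. So $|\nabla^\alpha U\psi_L|\le CL^{(1-|\alpha|)/2}$, and $\Lambda_1\le CL^{-1/2}$. By the proof of Theorem \ref{t2} and the last claim of Lemma \ref{clt}, the average of $|\nabla U\psi_L-a|^2$ over $D_L:=\Z^d\cap\Pi_L^{-1}[0,1]^d$ tends to $0$. Note that $|D_L|\sim L^{(d+1)/2}$.

Next let $w:=G_\delta\psi_L$, and let $P_\omega$ be the quenched transition operator. The function $w$ is bounded, it is summable against $\pi$, and $w=\psi_L+\delta P_\omega w$. By the invariance of $\pi$,
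$$\sum_{x,e}\pi(x)\omega(x,e)(w(x+e)-w(x))^2=2\sum_x\pi\,w\,(w-P_\omega w)\le\frac2\delta\sum_x\pi\,w\,\psi_L.$$
We have $\sum_x|\psi_L(x)|\le CL^{d/2}$. The moment bound on $N_m$ gives $\|w(x)\|_2\le CL^{1/2}$, uniformly in $\delta$. Taking expectations and using Fatou's lemma as $\delta\to1$, we get
$$\sum_x\E\Big[\pi(x)\sum_e(u_L(x+e)-u_L(x))^2\Big]\le C|D_L|.$$
By Markov's inequality there are points $x_L\in D_L$ at which this summand stays bounded and $\nabla U\psi_L(x_L)\to a$. Translate $\psi_L$ so that $x_L=0$. This gives \eqref{seq2}, and \eqref{seq1} for $z=0$. For other $z$, apply Lemma \ref{taylor} with $K=0$ and $B=1_{\{z\}}$ to $\nabla_j\psi_L$.

\medskip\noindent
\emph{Step 2: the influence of the origin tends weakly to zero.} Let $Y_L$ and $W_L$ be the variables of Section \ref{incr} associated with $\psi_L$. Thus
$$W_L=\pi^0(0)I_L,\qquad I_L:=\sum_e\eta(e)\big(u_L(e)-u_L(0)\big).$$
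By \eqref{seq2}, $\sqrt{\pi(0)}\,I_L$ is bounded in $L^2$. By Lemma \ref{resample}(ii),
$$\big(\pi^0(0)/\sqrt{\pi(0)}\big)^4\le\big(\pi^0(0)G^0(0,0)\big)^2,$$
which is integrable. So $W_L$ is bounded in $L^{4/3}$.

By Proposition \ref{main} and \eqref{seq1}, $\Delta_z\to a\cdot\zeta(\theta_z\omega)=0$ in $L^2$ for every $z$. By \eqref{hoef}, $\E[Y_L|\omega_A]-\E Y_L\to0$ in $L^2$ for every finite $A$. If $0\in A$, then $\E[W_L|\omega_A,\omega^0(0)]$ is the difference of the values of this function at $\omega$ and at $\omega^0$. So it tends to $0$ as well. Bounded local functions are dense in $L^4$, and therefore $W_L\to0$ weakly in $L^{4/3}$.

\medskip\noindent
\emph{Step 3: conclusion.} Let $h$ be as in Lemma \ref{resample}(iv). It does not depend on $\omega(0)$, so $h\le\pi^0(0)$. Fix $\epsilon>0$ and a bounded measurable function $F$ of a single site. Testing $W_L$ against the bounded variable $1_{\{h\ge\epsilon\}}F(\omega^0(0))/\pi^0(0)$ gives
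$$\E\big[1_{\{h\ge\epsilon\}}F(\omega^0(0))\,I_L\big]\to0.$$
Since $u_L=\psi_L+P_\omega u_L$, we have $I_L=-\psi_L(0)-\sum_e\omega^0(0,e)(u_L(e)-u_L(0))$. Here $\psi_L(0)\to0$, and the copy $\omega^0(0)$ is independent of $\omega$. Hence
\begin{equation}\label{last}
\sum_e\E\big[F(\omega(0))\,\omega(0,e)\big]\ \E\big[1_{\{h\ge\epsilon\}}(u_L(e)-u_L(0))\big]\to0.
\end{equation}
By \eqref{reg} with $R=1$, Lemma \ref{taylor} and \eqref{seq1},
$$\E[u_L(e)-u_L(0)|\F_1]\to a\cdot(\chi_1(e)-\chi_1(0))\qquad\text{in }L^2.$$
By Wald's identity and (R3), $\E\chi_1(x)=x^\perp+E_0X^\perp_{\tau_1}$. So the limit has mean $a\cdot e^\perp$. The variable $h$ is $\F_1$-measurable and almost surely positive. Letting $L\to\infty$ and then $\epsilon\to0$ in \eqref{last}, we obtain
$$\E\big[F(\omega(0))\,a\cdot\dd(\omega)^\perp\big]=0.$$
As $F$ is arbitrary, $a\cdot\dd^\perp=0$ almost surely. This completes the proof of Theorem \ref{t1}. \qed

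\end{document}
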